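# On the orthogonality of random nonlinear waves to Gaussian measures in dimension four and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nonlinear wave equation on the $d$-dimensional torus with Gaussian initial data. When $d=2,3$ and the data are smooth enough, the law of the solution is known to remain equivalent to the initial law. Gunaratnam, Oh, Tzvetkov and Weber asked what happens in higher dimensions. We show that when $d\ge4$ the law at every nonzero time is orthogonal to the initial law, and indeed to every Gaussian measure. For the energy-critical cubic equation on $\mathbb T^4$ this holds at every positive regularity, including the range where the flow is only known to exist almost surely. Informally, position and velocity share their principal irregular term, while their second irregular terms differ by the random potential that the wave generates. When $d\geq4$ this potential can be estimated consistently from the high frequencies alone. We extend the orthogonality to all Gaussian measures to nonlinear Schrödinger equations.

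## 1. Introduction

A standard way to describe a wave statistically is to draw its initial state from a Gaussian random field and evolve it by a deterministic equation. Consider
$$\partial_t^2w+(1-\Delta)w+f(w)=0 \tag{1}$$
on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, where $f$ is a real polynomial of degree $p\ge2$. The choice $f(w)=w^3-w$ gives the defocusing cubic wave equation. Put $\omega=(1-\Delta)^{1/2}$ and combine position and velocity into $u=w+i\omega^{-1}\partial_tw$. The initial state is
$$u_0=\sum_{n\in\mathbb Z^d}c_ng_ne_n,\qquad c_n=\sigma(\alpha^2+|n|^2)^{-s/2},\qquad s=\nu+d/2, \tag{2}$$
where $e_n(x)=e^{in\cdot x}$, the $g_n$ are independent standard complex Gaussians, and $\sigma,\alpha,\nu>0$. Thus the real and imaginary parts of $u_0$ are independent periodic Matérn fields of smoothness $\nu$. Write $\mu$ for the law of $u_0$ and $\mu_t$ for the law of $u(t)$.

The basic question, in a program begun by Tzvetkov [26], is whether $\mu$ is *quasi-invariant*, that is, whether $\mu_t$ has the same null sets as $\mu$. For the defocusing cubic equation with smooth enough data the answer is yes when $d=2$ (Oh and Tzvetkov [18]) and when $d=3$ (Gunaratnam, Oh, Tzvetkov and Weber [11], extended by Sosoe, Trenberth and Xian [22]). The problem in higher dimensions is posed in Section 1.2(iv) of [11]. We shall see that the answer is no for every $d\ge4$. Moreover, the failure cannot be repaired by renormalizing the mass, or by any other change of the Gaussian reference measure.

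The reason comes from spatial statistics. Anderes [1] separated the scale of a Matérn field from its variance by combining two quadratic variations so that the principal irregular term of the covariance cancels. At frequency $N$ what remains is the second irregular term, of relative size $N^{-2}$, against a sampling error of relative size $N^{-d/2}$. This gives a consistent estimate when $d>4$, and consistency gives orthogonality.

In (1), an oscillation of high frequency $n$ feels the potential $V=f'(w)$. Equipartition of energy then suggests that, near a point $x$,
$$\frac{\text{spectral density of }\omega^{-1}\partial_tw}{\text{spectral density of }w}\approx1+\frac{V(t,x)}{|n|^2}.$$
We therefore subtract the quadratic variation of the velocity from that of the position. The new feature is that the coefficient being estimated is a nonlinear function of the field itself. The field is no longer Gaussian, and its high frequencies reveal its low frequencies. We show that no Gaussian measure can imitate this.

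Most of the paper concerns (1). Section 3 treats the Schrödinger equation, for which quasi-invariance is known when $d\le3$ and the data are smooth enough [20, 24, 25].

There are several earlier negative results. Quasi-invariance fails for dispersionless models [17, 22] and for the heat and Navier–Stokes flows [15]. Coe and Tolomeo [9] proved orthogonality for the Szegő equation at low regularity, outside a countable set of times. The closest work is that of Coe [8], who proves singular evolution of Gaussian measures under a family of energy-critical and supercritical fractional Schrödinger equations. The discovery that high dimension can destroy quasi-invariance for a dispersive equation belongs to that paper, and we claim no priority for $\mu_t\perp\mu$ in the Schrödinger case. We settle the wave equation, at all positive regularities for the cubic equation on $\mathbb T^4$. For both equations we also obtain two conclusions which, to our knowledge, are new: an explicit reconstruction formula, and orthogonality to all Gaussian measures with no exceptional time.

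Finally we record the other ideas we borrow. That information accumulates logarithmically across scales when $d=4$ is known for Gaussian fields ([23, Section 6.7], [3, 19]). We split off the free evolution as in Burq and Tzvetkov [6] and paralinearize as in Bony [4]. For the Schrödinger equation we condition on low frequencies as in [5, 10], and we use a normal form in the manner of Shatah [21] and geometric optics as in [7]. Orthogonality to translates has a precedent in Hairer's note [12] on the $\Phi^4_3$ measure.

## 2. The nonlinear wave equation

Give $\mathbb T^d$ total mass one, and write $\omega(n)$ for the symbol of $\omega$. A solution of (1) means a solution of
$$u=z+\mathcal I f(w),\qquad z(t)=e^{-it\omega}u_0,\qquad \mathcal I\phi(t)=-i\int_0^te^{-i(t-\tau)\omega}\omega^{-1}\phi(\tau)\,d\tau,$$
where $w=\operatorname{Re}u$. We work in either of two settings.

* **(A)** $d\ge4$, $p$ is arbitrary, $\nu>d/2-1$, and $w\in L^\infty_tL^\infty_x$.
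* **(B)** $d=4$, $p\le3$, $\nu>0$, and $w\in L^3_tL^6_x$.

In each class the usual fixed point argument for $u-z$ gives almost sure local existence, uniqueness and measurable dependence on the data. Since solutions may blow up, let $\mathcal E_t$ be the event that the solution exists on the closed interval between $0$ and $t$. Define $\mu_t(\cdot)=\mathsf P(\mathcal E_t,\ u(t)\in\cdot)$, a measure on $L^2=L^2(\mathbb T^d;\mathbb C)$.

### 2.1. Estimating the potential when $d\ge4$

Fix a smooth radial function $\chi$, supported in $1<|\xi|<2$, with $\int\chi(\xi)|\xi|^{-2s-2}d\xi=1$. For $k\in\mathbb Z^d$ define the symmetric bilinear form
$$B_{N,k}(\phi,\psi)=N^{2\nu+2}\sum_{l+l'=k}\chi\Big(\frac{l-l'}{2N}\Big)\hat\phi(l)\hat\psi(l'). \tag{3}$$
There is no complex conjugate in (3). Hence $B_{N,k}(u,u)$ is the quadratic variation of $w$ minus that of $\omega^{-1}\partial_tw$, plus a cross term. With $N_j=2^j$ put
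$$S_k(u)=\lim_{J\to\infty}\frac1J\sum_{j=1}^JB_{N_j,k}(u,u) \tag{4}$$
whenever the limit exists, and let $S=(S_k)_{k\in\mathbb Z^d}$. Changing finitely many Fourier coefficients of $u$ does not change $S(u)$. The following lemma shows where the dimension enters.

**Lemma 1.** *The variables $B_{N_j,k}(z(t),z(t))$, $j\geq1$, are independent and centered, with variance $O(N_j^{4-d})$. In particular $S(z(t))=0$ with probability one when $d\ge4$.*

For the nonlinear evolution, the same statistic recovers the potential.

**Theorem 1.** *Suppose (A) or (B) holds and $t\ne0$. Then, with probability one on $\mathcal E_t$,*
$$S_k(u(t))=-\frac{\sigma^2}{2}\int_{\mathbb T^d}f'(w(t,x))e^{-ik\cdot x}dx\qquad\text{for all }k\in\mathbb Z^d. \tag{5}$$
*When $d>4$, the sequence $B_{N_j,k}(u(t),u(t))$ converges to this limit without averaging.*

For the defocusing cubic equation, the Fourier coefficients of $u(t)$ beyond any cutoff therefore determine the entire function $|w(t,\cdot)|$.

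### 2.2. Orthogonality when $d\geq4$

Since $S=0$ under $\mu$, Theorem 1 already distinguishes $\mu_t$ from $\mu$. The randomness of the limit in (5) gives more. By a Gaussian measure we mean any Gaussian measure on the real Hilbert space $L^2$. It need not be centered, stationary or nondegenerate.

**Theorem 2.** *Suppose (A) or (B) holds and $t\neq0$. Then $\mu_t$ is orthogonal to*

1. *every Gaussian measure;*
2. *every probability measure under which the Fourier coefficients are independent;*
3. *its own translate by any $\varphi\in L^2$ with $\operatorname{Re}\varphi\ne0$.*

Oh and Pocovnicu [16] proved that the defocusing cubic wave equation on $\mathbb T^4$ almost surely has a global solution, locally in $L^3_tL^6_x$, when the data are a Gaussian randomization of a pair in $H^r\times H^{r-1}$ with $0<r<1$. The data (2) are of this form for every $\nu>0$. Thus $\mathsf P(\mathcal E_t)=1$ for this equation, and we get the following.

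**Corollary 3.** *For $\partial_t^2w-\Delta w+w^3=0$ on $\mathbb T^4$, every $\nu>0$ and every $t\ne0$, the probability measure $\mu_t$ is orthogonal to every Gaussian measure.*

*Remark.* The condition $d\ge4$ is sharp by [11, 18, 22]. The condition $\nu>0$ is exactly what makes (2) a function. We do not claim that the bound $\nu>d/2-1$ in (A) is optimal.

## 3. Beyond the wave equation

The proof of Theorem 1 uses the derivative gained by $\mathcal I$. We now show that the same statistic works for an equation with no such gain. Consider
$$i\partial_tu=-\Delta u+F(u),\qquad F(u)=\lambda|u|^{2m}u, \tag{6}$$
with $\lambda\ne0$ real, $m\geq1$ an integer, and data (2). Solutions are taken continuous in time with values in the algebra $\mathcal A$ of absolutely convergent Fourier series. Define $\mathcal E_t$ and $\mu_t$ as before, and put
$$V(u)=\lambda(m+1)|u|^{2m},\qquad W(u)=\lambda m|u|^{2m-2}u^2,\qquad\theta(t)=\int_0^t\!\!\int_{\mathbb T^d}V(u).$$
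Here $V=\partial_uF$ and $W=\partial_{\bar u}F$.

Let $\gamma_k(t)$ be the mean value over $\mathbb Z^d$ of $l\mapsto e^{-it(|l|^2+|k-l|^2)}$. If $t/\pi$ is rational, this function is periodic and the mean is a Gauss sum. Otherwise $\gamma_k(t)=0$ by Weyl's equidistribution theorem.

**Theorem 4.** *Let $d\ge4$, $\nu>d/2+2$ and $t\ne0$. Define $S$ by (4) with $N_j=2^{2^j}$. Then, with probability one on $\mathcal E_t$, the solution of (6) satisfies*
$$S_k(u(t))=\sigma^2\Big[\gamma_k(t)e^{-2i\theta(t)}\widehat{W(u_0)}(k)-\widehat{W(u(t))}(k)\Big]\qquad\text{for all }k. \tag{7}$$
*Moreover, $\mu_t$ is orthogonal to every Gaussian measure and to every probability measure with independent Fourier coefficients.*

When $t/\pi$ is irrational, the high frequencies thus determine $u(t)^2$. At rational times an echo of the initial state appears in (7). We will show that the echo cannot cancel the signal, even at the times when the linear flow is the identity.

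## Appendix A: Proofs

We first fix notation. The function $\bar u(-t)$ solves the same equation as $u$, and $\bar u_0$ has law $\mu$, so we may take $t>0$. Fix $k$, let $N$ run through the large terms of $(N_j)$, and write $B=B_{N,k}$. The norms $L^aL^b$ and the integral $\iint$ are over $[0,t]\times\mathbb T^d$.

Constants in $\lesssim$ do not depend on $N$, but in pathwise bounds they may depend on the realization. We write $X_N\preceq N^\beta$ if, almost surely on $\mathcal E_t$, $|X_N|\lesssim N^{\beta+\epsilon}$ for every $\epsilon>0$. By Borel–Cantelli this holds whenever $\mathsf E|X_N|\lesssim N^\beta\log N$. The positive constant $\delta$ may decrease from line to line.

The spectrum of a function is the support of its Fourier transform. Let $P_{\le K}$ be a smooth radial multiplier equal to $1$ for $|n|\le K/2$ and to $0$ for $|n|\ge K$, and put $P_{>K}=1-P_{\le K}$. Let $\Pi_N$ be the projection onto $N/2\le|n|\le4N$, and let $\Delta_h\phi=\phi(\cdot+h)-\phi$. Then
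$$|B(\phi,\psi)|\lesssim N^{2\nu+2}\|\Pi_N\phi\|_2\|\Pi_N\psi\|_2. \tag{8}$$

**Proof of Lemma 1.** The field $z(t)$ has law $\mu$. The products $g_lg_{l'}$ are centered, and they are orthogonal for distinct unordered pairs. The variance is therefore $O(N^{4\nu+4}N^{d-4s})=O(N^{4-d})$. The $j$th variable involves only those $g_l$ with $N_j<|l-k/2|<2N_j$, which gives independence. Kolmogorov's strong law finishes the proof. ∎

Until the end of the proof of Theorem 2, put
$$y=u-z,\qquad\zeta=\operatorname{Re}z,\qquad v=\operatorname{Re}y,\qquad V=f'(w).$$
The next proof shows that (B) with $\nu>1$ is contained in (A), so in case (B) we suppose $\nu\le1$. Define three spaces as follows.

* In case (A), $\mathcal X=\mathcal Z=L^\infty L^\infty$ and $\mathcal Y=L^\infty L^2$.
* In case (B), $\mathcal X=\mathcal Y=L^3L^6$ and $\mathcal Z=L^{3/2}L^3$.

By Hölder's inequality, a product of at most $p-1$ functions from $\mathcal X$ lies in $\mathcal Z$, and $\mathcal Z\cdot\mathcal Y\subset L^1L^2$.

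**Lemma 2.** *Almost surely on $\mathcal E_t$, we have $y\in C([0,t];H^r)$ for all $r<\nu+1$, and $V\in C([0,t];L^2)$. Moreover, for $\phi\in\{\zeta,v\}$, $\epsilon>0$ and all $K\geq1$,*
$$\|P_{>K}\phi\|_{\mathcal Y}\lesssim K^{-\nu+\epsilon},\qquad\|P_{>K}\phi\|_{\mathcal X}+\|P_{>K}V\|_{\mathcal Z}\lesssim K^{-\delta}.$$

*Proof.* The dyadic block of $\zeta$ at frequency $K$ is pointwise Gaussian with standard deviation $O(K^{-\nu})$. Its space-time gradient has standard deviation $O(K^{1-\nu})$. Take $q$th moments, with $q$ large, in
$$\|\phi\|_{L^\infty L^\infty}\lesssim K^{(d+1)/q}\big(\|\phi\|_{L^qL^q}+K^{-1}\|\nabla_{\tau,x}\phi\|_{L^qL^q}\big). \tag{9}$$
This shows that the block is almost surely $O(K^{-\nu+\epsilon})$ uniformly. Hence $\zeta$ is continuous and obeys the stated bounds.

In case (A), suppose $w\in L^\infty H^r$ with $0\le r<\nu$. Since $H^r\cap L^\infty$ is an algebra, $f(w)\in L^\infty H^r$, and so $y\in C([0,t];H^{r+1})$. Iterating from $r=0$ gives the regularity of $y$. The bounds on $v$ follow by Sobolev embedding, because $\nu+1>d/2$.

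In case (B) we use the energy and Strichartz estimates
$$\|\mathcal I\phi\|_{L^\infty H^1}+\|\operatorname{Re}\mathcal I\phi\|_{L^3L^6}\lesssim\|\phi\|_{L^1L^2}$$
for real $\phi$. These pass from $\mathbb R^4$ [14] to $\mathbb T^4$ by finite speed of propagation. We also have
$$\|\Delta_hf(w)\|_2\lesssim(1+\|w\|_6^2)(\|\Delta_h\zeta\|_6+\|\Delta_hv\|_6).$$
Cut $[0,t]$ into finitely many intervals on which $1+\|w\|_6^2$ is small in $L^{3/2}$, and absorb the last term on each interval in turn. This gives
$$\|\Delta_hy\|_{L^\infty H^1}+\|\Delta_hv\|_{L^3L^6}\lesssim\|\Delta_h\zeta\|_{L^3L^6}\lesssim|h|^r\qquad(r<\nu,\ r\le1),$$
which proves the claims about $y$ and $v$ when $\nu\le1$. If $\nu>1$ it gives $\nabla w\in L^3L^6$. The same argument then applies to $\Delta_h\nabla v$, with an extra source $\Delta_hf'(w)\nabla w$ that is $O(|h|)$ in $L^1L^2$. So $y\in L^\infty H^{2+\delta}\subset L^\infty L^\infty$, and we are in case (A).

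The continuity of $V$ follows from $H^r\subset L^\infty$ for $r>d/2$ in case (A), and from $H^1\subset L^4$ in case (B). Its bound follows from $P_{>K}V=P_{>K}[f'(w)-f'(P_{\le K/(2p)}w)]$. ∎

Now put
$$L=N^{1/(2d)},\qquad V_L=P_{\le L}V,\qquad y^\sharp=\mathcal I(V_L\zeta),\qquad v^\sharp=\operatorname{Re}y^\sharp.$$

**Lemma 3.** *For each fixed $c>0$, $\ \|P_{>cN}(y-y^\sharp)\|_{L^\infty L^2}\preceq N^{-\nu-1-\delta}$.*

*Proof.* In this proof write $\phi_-=P_{\le cN/(4p)}\phi$ and $\phi_+=\phi-\phi_-$. The multiplier $P_{>cN}$ annihilates $f(w_-)$ and $V_L\zeta_-$. What remains of $f(w)-V_L\zeta$ is
$$[f(w)-f(w_-)-Vw_+]+(V-V_L)w_++V_Lv_+.$$
We bound the three terms in $L^1L^2$ by Lemma 2. By Taylor's formula the first is $\lesssim\|w_+\|_{\mathcal X}\|w_+\|_{\mathcal Y}\preceq N^{-\nu-\delta}$. The second is $\preceq L^{-\delta}N^{-\nu}$. Since $\|V_L\|_{L^\infty L^\infty}\lesssim L^{d/2}=N^{1/4}$, the third is $\preceq N^{-\nu-3/4}$. Applying $P_{>cN}\mathcal I$ gains a factor $N^{-1}$. ∎

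**Lemma 4.** *Let $A$ range over a bounded subset of $C^\infty(\mathbb R^d)$, with supports in $1\le|\xi|\le2$. Uniformly for $0\le\tau\le t$,*
$$\Big|N^{-d}\sum_{n\in\mathbb Z^d-k/2}A(n/N)e^{-2i\tau|n|}\Big|\lesssim(1+N\tau)^{-2}+N^{-(d-1)/2}.$$

*Proof.* By Poisson summation the left side is at most
$$\sum_{q\in\mathbb Z^d}\Big|\int A(\xi)e^{-2iN(\tau|\xi|+\pi q\cdot\xi)}d\xi\Big|.$$
Radial integration by parts bounds the term $q=0$ by $O((1+N\tau)^{-2})$. If $\pi|q|>2t$, the phase is nonstationary and the term is $O((N|q|)^{-d-1})$. Each of the finitely many other terms is $O(N^{-(d-1)/2})$, by stationary phase on the spheres $|\xi|=\text{const}$. ∎

When we apply Lemma 4 we use that, for a fixed vector $b$, the functions $\xi\mapsto\omega(N\xi+b)-N|\xi|$ are bounded in $C^\infty$ on the annulus. Such differences of phases can therefore be absorbed into $A$.

By the definition of $\mathcal I$ we have $B(z(t),y(t))=\iint\Psi f(w)$, where
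$$\Psi(\tau)=-iN^{2\nu+2}\sum_{l+l'=k}\chi_l\,\frac{e^{-it\omega(l)-i(t-\tau)\omega(l')}}{\omega(l')}\,c_lg_l\,e_{-l'},\qquad\chi_l=\chi\Big(\frac{l-l'}{2N}\Big).$$
This Gaussian field has spectrum in $3N/4\le|n|\le3N$, and (9) gives
$$\|\Psi\|_{L^\infty L^\infty}\preceq N^{\nu+1}. \tag{10}$$
Put $v_<=P_{\le N/(2p)}v$ and $v_>=v-v_<$. The next lemma produces the limit in (5).

**Lemma 5.** *Almost surely on $\mathcal E_t$, $\ \iint\Psi f(\zeta+v_<)\to-\frac{\sigma^2}4\hat V(t,k)$.*

*Proof.* The variance of $\zeta(\tau,x)$ is constant. Let $H_j$ be the monic Hermite polynomials for this variance, and expand $f(a+b)=\sum_{j=0}^pH_j(a)f_j(b)$, where $\deg f_j\le p-j$. Then $f'(a+b)=\sum_jjH_{j-1}(a)f_j(b)$. Wick's formula [13, Chapter 3] gives
$$\Psi H_j(\zeta)=\Xi_j+j\,\mathsf E[\Psi\zeta]\,H_{j-1}(\zeta),$$
where $\Xi_j$ is the Wick product of $\Psi$ with $j$ copies of $\zeta$. Direct computation shows that $\mathsf E[\Psi\zeta](\tau,x)=K_N(t-\tau)e_{-k}(x)$, with
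$$K_N(\tau)=-\frac i2N^{2\nu+2}\sum_{l+l'=k}\chi_l\frac{c_l^2}{\omega(l')}e^{-i\tau\Omega_l},\qquad\Omega_l=\omega(l)+\omega(l').$$
Hence, pathwise,
$$\iint\Psi f(\zeta+v_<)=\int_0^tK_N(t-\tau)\,\widehat{f'(\zeta+v_<)}(\tau,k)\,d\tau+\sum_j\iint\Xi_jf_j(v_<). \tag{11}$$

Lemma 4 gives $|K_N(\tau)|\lesssim N(1+N\tau)^{-2}+N^{-1/2}$. Together with the normalization of $\chi$, it also gives
$$\int_0^tK_N=-\frac12N^{2\nu+2}\sum_{l+l'=k}\chi_l\frac{c_l^2}{\omega(l')\Omega_l}\big(1-e^{-it\Omega_l}\big)\longrightarrow-\frac{\sigma^2}4.$$
By Lemma 2, $\widehat{f'(\zeta+v_<)}(\tau,k)$ converges uniformly to the continuous function $\hat V(\tau,k)$. So the first term of (11) has the asserted limit.

It remains to show that the sum in (11) tends to zero. Each $f_j(v_<)$ has spectrum in $|n|\le N/2$, so the term $j=0$ vanishes. Let $j\ge1$ and $|n|\le N/2$. Since $2s>d$, the $j$-fold convolution of $(c_n^2)$ is $O(\omega(n)^{-2s})$. The isometry for Wick products therefore gives
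$$\mathsf E|\hat\Xi_j(\tau,n)|^2\lesssim N^{4\nu+2}\sum_{l+l'=k}\chi_l^2c_l^2\,\omega(n+l')^{-2s}\lesssim N^{2-d}.$$
These coefficients are orthogonal because $e_k\Xi_j$ is a stationary field. Thus $\Theta_j=\sum_{|n|\le N/2}\omega(n)^{-2}\hat\Xi_j(n)e_n$ has pointwise variance
$$\lesssim N^{2-d}\sum_{|n|\le N/2}\omega(n)^{-4}\lesssim N^{-2}\log N.$$
All moments are equivalent on a fixed Wiener chaos [13, Chapter 5], so $\|\Theta_j\|_{L^4L^4}\preceq N^{-1}$. Therefore
$$\iint\Xi_jf_j(v_<)=\iint\Theta_j\,(1-\Delta)f_j(v_<)\longrightarrow0,$$
provided that $\|(1-\Delta)f_j(v_<)\|_{L^\infty L^{4/3}}\preceq N^{1-\delta}$.

In case (A) this norm is bounded, since $H^r$ is an algebra for $r>d/2\ge2$. In case (B) we have $\deg f_j\le2$ and
$$\|\Delta(v_<^2)\|_{4/3}\lesssim\|v_<\|_4\|\Delta v_<\|_2+\|\nabla v_<\|_4\|\nabla v_<\|_2\lesssim\|v_<\|_{H^1}\|v_<\|_{H^2}\preceq N^{1-\nu}.$$
The lower order terms obey the same bound. ∎

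**Lemma 6.** *Almost surely on $\mathcal E_t$, both $B(y^\sharp(t),y^\sharp(t))$ and $\iint\Psi V_Lv^\sharp$ tend to zero.*

*Proof.* Each quantity has the form
$$\sum_{|k_1|,|k_2|\le L}\int_0^t\!\!\int_0^t\hat V_L(\tau_1,k_1)\hat V_L(\tau_2,k_2)\,G\,d\tau_1d\tau_2. \tag{12}$$
For the first,
$$G=-N^{2\nu+2}\sum_{l+l'=k}\chi_l\frac{e^{-i(t-\tau_1)\omega(l)-i(t-\tau_2)\omega(l')}}{\omega(l)\omega(l')}\hat\zeta(\tau_1,l-k_1)\hat\zeta(\tau_2,l'-k_2).$$
For the second, $G=0$ if $\tau_2>\tau_1$, and otherwise
$$G=iN^{2\nu+2}\sum_{l+l'=k}\chi_l\frac{e^{-it\omega(l)-i(t-\tau_1)\omega(l')}\sin\big((\tau_1-\tau_2)\omega(l'-k_1)\big)}{\omega(l')\omega(l'-k_1)}c_lg_l\,\hat\zeta(\tau_2,l'-k_1-k_2).$$

In both cases $G$ is a sum of $O(N^d)$ terms of size $O(N^{-d})$ in $L^2(\mathsf P)$, and each term is independent of all but boundedly many others. So $|\mathsf EG|\lesssim1$ and $\mathsf E|G-\mathsf EG|\lesssim N^{-d/2}$. The coefficients $\hat V_L$ are bounded pathwise. Hence replacing $G$ by $\mathsf EG$ changes (12) by an amount $\preceq L^{2d}N^{-d/2}\le N^{-1}$. This step needs no independence between $V$ and $G$.

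Next,
$$\mathsf E\,\hat\zeta(\tau_1,n)\hat\zeta(\tau_2,n')=\tfrac12c_n^2\cos\big((\tau_1-\tau_2)\omega(n)\big)1_{n+n'=0},$$
$$\mathsf E\,g_n\hat\zeta(\tau_2,n')=\tfrac12c_ne^{i\tau_2\omega(n)}1_{n+n'=0}.$$
Thus $\mathsf EG=0$ unless $k_1+k_2=k$. Fix such $k_1,k_2$ and expand the sine or cosine into exponentials. Then $\mathsf EG$ becomes two sums of the type in Lemma 4, with $\tau=t-\tau_1$ and $\tau=t-\tau_2$. So $\mathsf EG\to0$ whenever $\tau_1,\tau_2<t$. Dominated convergence completes the proof, since
$$\sum_{k_1}|\hat V(\tau_1,k_1)\hat V(\tau_2,k-k_1)|\le\|V\|_{L^\infty L^2}^2.\qquad∎$$

**Proof of Theorem 1.** At time $t$ we have $B(u,u)=B(z,z)+2B(z,y)+B(y,y)$. By (8) and Lemmas 2 and 3, $B(y,y)-B(y^\sharp,y^\sharp)\preceq N^{-\delta}$. Hence $B(y,y)\to0$ by Lemma 6.

For the cross term write $f(w)=f(\zeta+v_<)+Vv_>+R$. Taylor's formula gives
$$\|R\|_{L^1L^1}\lesssim\|v_>\|_{L^\infty L^2}\|v_>\|_{\mathcal Y}\preceq N^{-2\nu-1},$$
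so $\iint\Psi R\preceq N^{-\nu}$ by (10).

In $\iint\Psi Vv_>$, replace $V$ by $V_L$ and then $v_>$ by $P_{>N/(2p)}v^\sharp$. By (10) and Lemmas 2 and 3, each replacement costs $\preceq N^{-\delta}$. The projection may then be dropped, because $\Psi V_L$ has spectrum in $|n|\ge N/2$. So this term tends to zero by Lemma 6.

Lemma 5 now yields
$$B(u,u)-B(z,z)\longrightarrow-\tfrac12\sigma^2\hat V(t,k).$$
Lemma 1 gives (5). When $d>4$ it also gives $B(z,z)\to0$, by Borel–Cantelli. ∎

The next lemma converts estimation into orthogonality. It applies to either choice of $(N_j)$.

**Lemma 7.** *Let $\rho$ be a finite measure on $L^2$ with the following properties.*

*(a) $S$ exists $\rho$-almost everywhere, and its law has no atoms.*

*(b) For every deterministic sequence $\phi_N=\Pi_N\phi_N$ with $\|\phi_N\|_2\le1$, we have $\int u\phi_N=o(N^{-\nu-1})$ for $\rho$-almost every $u$.*

*Then for each $\varphi\in L^2$ there is a Borel set $G_\varphi$ of full $\rho$-measure such that*
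$$u,\ u+\varphi\in G_\varphi\quad\Longrightarrow\quad S(u+\varphi)=S(u). \tag{13}$$
*Moreover, $\rho$ is orthogonal to every Gaussian measure and to every probability measure with independent Fourier coefficients.*

*Proof.* The functional $u\mapsto\int u\,\overline{\Pi_N\varphi}$ has norm $\|\Pi_N\varphi\|_2$. By (8), the functional $u\mapsto B_{N,k}(u,\varphi)$ has norm $O(N^{2\nu+2}\|\Pi_N\varphi\|_2)$. Let $G_\varphi$ be the set where $S$ exists and (b) holds for the normalizations of these countably many sequences.

Suppose $u,u+\varphi\in G_\varphi$. Evaluating the first functional at both points and subtracting gives $\|\Pi_N\varphi\|_2=o(N^{-\nu-1})$. The second functional then gives
$$B(u+\varphi,u+\varphi)-B(u,u)=B(u+\varphi,\varphi)+B(u,\varphi)=o(1).$$
This proves (13).

Let $\Gamma$ be Gaussian, and let $H_0$ be the rational span of an orthonormal basis of its Cameron–Martin space. Every Borel set invariant under translation by $H_0$ has $\Gamma$-measure $0$ or $1$ [2, Section 2.5]. Suppose that some nonzero measure lies below both $\rho$ and $\Gamma$. By (a), the set $\bigcap_{\varphi\in H_0}G_\varphi$ then contains Borel sets $G_1,G_2$ of positive $\Gamma$-measure on which $S$ takes disjoint sets of values. But $G_1+H_0$ has full $\Gamma$-measure, so it meets $G_2$. This contradicts (13).

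If the Fourier coefficients are independent, Kolmogorov's zero–one law shows that $S$ is either almost surely undefined or almost surely constant. Orthogonality again follows from (a). ∎

**Lemma 8.** *Let $w_1,w_2$ be the solutions with two independent copies of the data. Almost surely, if both exist up to time $t$, the set $Z=\{x:w_1(t,x)=w_2(t,x)\}$ has Lebesgue measure zero.*

*Proof.* Fix an integer $q>\nu+1$ and let $h=(2^{-j},0,\dots,0)$ with $j\to\infty$. The set $Z_h=\bigcap_{a=0}^q(Z-ah)$ has measure tending to $|Z|$. On $Z_h$ we have, at time $t$,
$$\Delta_h^q(\zeta_1-\zeta_2)=-\Delta_h^q(v_1-v_2).$$
By Lemma 2 the right side is $O(|h|^{\nu+1/2})$ in $L^2$. So its modulus exceeds $|h|^{\nu+1/4}$ only on a set of measure $o(1)$.

The left side is Gaussian with variance $\sum_nc_n^2|e^{in\cdot h}-1|^{2q}\gtrsim|h|^{2\nu}$. Hence the set where its modulus is at most $|h|^{\nu+1/4}$ has expected measure $O(|h|^{1/4})$, which is summable in $j$. Therefore $|Z_h|\to0$ almost surely. ∎

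**Proof of Theorem 2.** We first verify (b) for $\rho=\mu_t$. The variable $\int z(t)\phi_N$ has standard deviation $O(N^{-s})$, and $s\ge\nu+2$. By Lemma 3, $\int(y-y^\sharp)(t)\phi_N\preceq N^{-\nu-1-\delta}$. Finally,
$$\int y^\sharp(t)\phi_N=\sum_{|k_1|\le L}\int_0^t\hat V_L(\tau,k_1)G(\tau,k_1)\,d\tau,$$
where each $G(\tau,k_1)$ is a centered Gaussian with standard deviation $O(N^{-s-1})$. This term is $\preceq L^dN^{-s-1}\le N^{-s}$. So (b) holds.

Next, let $Z_0\subset\mathbb T^d$ have positive measure. For $x\in Z_0$ let $Q_x$ be a nonzero polynomial of degree less than $p$, with deterministic measurable coefficients. We claim that
$$\mathsf P\big(\mathcal E_t,\ Q_x(w(t,x))=0\text{ for almost every }x\in Z_0\big)=0. \tag{14}$$
Otherwise, with positive probability, $p$ independent copies of $w$ would all lie in this event. Two of them would then coincide on a set of positive measure, contrary to Lemma 8.

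Take $Q_x(r)=f'(r)-a(x)$ for an arbitrary function $a$. Then (14) shows that the law of $f'(w(t))$ has no atoms, which is (a) by Theorem 1. Parts 1 and 2 now follow from Lemma 7.

For part 3 take $Z_0=\{\operatorname{Re}\varphi\ne0\}$ and $Q_x(r)=f'(r+\operatorname{Re}\varphi(x))-f'(r)$. Let $G$ consist of those $u\in G_\varphi$ that satisfy (5) and for which $f'(\operatorname{Re}(u+\varphi))\ne f'(\operatorname{Re}u)$. By (14), $G$ has full $\mu_t$-measure. By (13), $G$ and $G-\varphi$ are disjoint. ∎

We turn to equation (6). From now on $\omega=-\Delta$ and $N_j=2^{2^j}$, and the letters $v,V,\zeta$ take new meanings. Define
$$[\phi]_{r,n}=\sum_l(1+|l-n|)^r|\hat\phi(l)|,\qquad[\phi]_r=[\phi]_{r,0},$$
so that $[\cdot]_0$ is the norm of $\mathcal A$. The linear flow preserves these norms, and
$$[\bar\phi]_{r,-n}=[\phi]_{r,n},\qquad[\phi\psi]_{r,n}\lesssim[\phi]_0[\psi]_{r,n}+[\phi]_r[\psi]_0. \tag{15}$$
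By the contraction principle, the set $\mathcal O\subset\mathcal A$ of data whose solution exists on $[0,t]$ is open, and the solution is a real analytic function of the data on $\mathcal O$. By (15) and Gronwall's inequality, $[u(\tau)]_r\lesssim[u_0]_r$, with a constant that depends on the solution only through $\sup_\tau[u(\tau)]_0$.

Fix $r_0$ with $2<r_0<s-d$, so that $[u_0]_{r_0}<\infty$ almost surely. Since $\nu>d/2+2$, we can choose $0<\eta<1/4$ with $(1-\eta)(2\nu-d/2)>\nu+2$. Put $M=N^{1-\eta}$, and let $v$ solve (6) with data $\sum_{|n|\le M}c_ng_ne_n$.

On $\mathcal E_t$ this solution exists on $[0,t]$ for large $N$. Uniformly in time, $v\to u$ in $[\cdot]_{r_0}$ and $\dot v\to\dot u$ in $[\cdot]_{r_0-2}$. With $V=V(v)$ and $W=W(v)$, define $a_n,b_n$ by
$$i\dot a_n=(\omega+V)a_n+W\bar b_n,\qquad i\dot b_n=(\omega+V)b_n+W\bar a_n,\qquad a_n(0)=e_n,\quad b_n(0)=0.$$
The linearization of (6) at $v$ sends $ge_n$ to $ga_n+\bar gb_n$. By (15) and Gronwall's inequality, for every $r\geq0$ and uniformly in $n$,
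$$[a_n]_{r_0,n}+[b_n]_{r_0,-n}\lesssim1,\qquad[v]_r+[a_n]_{r,n}+[b_n]_{r,-n}\lesssim M^r. \tag{16}$$
Set
$$u^\sharp=\sum_{N/4\le|n|\le8N}c_n\big(g_na_n(t)+\bar g_nb_n(t)\big).$$

**Lemma 9.** *We have $\|u^\sharp\|_2\preceq N^{-\nu}$ and $\|\Pi_N(u(t)-u^\sharp)\|_2\preceq N^{-\nu-2-\delta}$.*

*Proof.* The linearized flow is bounded on $L^2$ in terms of $\sup_\tau[v]_0$, which gives the first bound.

Gronwall's inequality gives $[u-v]_0\preceq M^{d/2-\nu}$ and $\|u-v\|_2\preceq M^{-\nu}$. The difference $u-v$ solves the linearized equation with a source that is $O(|u-v|^2)$. Hence
$$\Big\|u-v-\sum_{|n|>M}c_n(g_na_n+\bar g_nb_n)\Big\|_2\preceq M^{d/2-2\nu}\le N^{-\nu-2-\delta}.$$
Now apply $\Pi_N$. By (16) and $\sum c_n|g_n|<\infty$, the term $v$ and the terms with $|n|\notin[N/4,8N]$ contribute $O((M/N)^r)$ for every $r$. ∎

Call $\xi\in\mathbb R^d$ *generic* if $\xi\cdot l\ne0$ for all nonzero $l\in\mathbb Z^d$. Call a sequence of sources $E$ *negligible* if
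$$\sup_{\tau\le t}\Big[\int_0^\tau e^{i\tau'\omega}E(\tau')\,d\tau'\Big]_0\to0.$$
By Gronwall's inequality, a negligible source changes a bounded solution of (6), or of $i\dot\phi=(\omega+V)\phi$, by $o(1)$ in $\mathcal A$.

We use the following test, which comes from the Riemann–Lebesgue lemma. Suppose that $E$ can be approximated, to any fixed accuracy in $C([0,t];\mathcal A)$, by a bounded number of terms $\beta(\tau)e^{-i\tau\Omega}e_l$. Suppose also that the $\beta$ are bounded and equicontinuous and that $\big|\Omega-|l|^2\big|\to\infty$. Then $E$ is negligible.

**Lemma 10.** *On $\mathcal E_t$, $[b_n]_0\lesssim|n|^{-2}$. If $n/N\to\xi$ with $\xi$ generic, then in $\mathcal A$*
$$a_n(t)=e^{-i\theta(t)}e^{-it\omega}e_n+o(1),$$
$$2|n|^2b_n(t)=e^{-i\theta(t)}e^{-it\omega}\big(W(u_0)e_{-n}\big)-W(u(t))\overline{a_n(t)}+o(1).$$

*Proof.* Define
$$T(\psi,\phi)=\sum_{l,l'}\frac{\hat\psi(l+l')\overline{\hat\phi(l')}}{1+|l|^2+|l'|^2}\,e_l.$$
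Since $|n|\le(1+|l'|)(1+|l'-n|)$, we have
$$[T(\psi,\phi)]_0\lesssim|n|^{-2}[\psi]_0[\phi]_{2,n}. \tag{17}$$
Also $(1+\omega)T(\psi,\phi)+T(\psi,\omega\phi)=\psi\bar\phi$. It follows that $\tilde b=b_n+T(W,a_n)$ solves $i\partial_\tau\tilde b=(\omega+V)\tilde b+E$, where
$$E=(1-V)T(W,a_n)+iT(\dot W,a_n)-T(W,Va_n)-T(W,W\bar b_n).$$
By (16) and (17), both $\tilde b(0)$ and $E$ are $O(|n|^{-2})$ in $\mathcal A$. So $[b_n]_0\lesssim|n|^{-2}$. Interpolating with (16) gives $[b_n]_{2,-n}\to0$, and hence the last term of $E$ is $o(|n|^{-2})$.

In the other terms, truncate $V,W,\dot W$ to frequencies $|l|\le K$ and $a_n$ to frequencies $|l'-n|\le K$. By (17), this changes $|n|^2E$ by $O(K^{2-r_0})$. The functions $e^{i\tau|l'|^2}\hat a_n(\tau,l')$ are uniformly Lipschitz, and $V,W,\dot W$ converge uniformly in time. The test therefore applies with $\Omega=-|l'|^2$, and $|n|^2E$ is negligible. The same truncation shows that
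$$2|n|^2T(W,a_n)=W\bar a_n+o(1). \tag{18}$$

For fixed $\psi\in\mathcal A$, the function $\phi=e^{-i\theta(\tau)}e^{-i\tau\omega}(\psi e_{\pm n})$ solves $i\dot\phi=(\omega+V)\phi$ up to the source $(\dot\theta-V)\phi$. This source is negligible. Indeed, the zero Fourier coefficient of $\dot\theta-V$ tends to zero, and genericity gives $\big||l\pm n|^2-|l'\pm n|^2\big|\to\infty$ for fixed $l\ne l'$.

Taking $\psi=1$ and using $[W\bar b_n]_0\to0$ gives the formula for $a_n$. Taking $\psi=W(u_0)$ and using (18) at time $0$ gives
$$2|n|^2\tilde b(t)=e^{-i\theta(t)}e^{-it\omega}\big(W(u_0)e_{-n}\big)+o(1).$$
Now use (18) at time $t$. ∎

Let $D_k(u_0)$ denote the right side of (7). It is a real analytic function on $\mathcal O$.

**Lemma 11.** *Every level set of $D=(D_k)$ is $\mu$-null.*

*Proof.* We first show that $D$ is not constant on any ball in $\mathcal O$. Suppose that it is constant on a ball centered at $u_*$.

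For $|\zeta|=1$ expand $F(\phi+A\zeta)=\sum_jF_j(\phi,A)\zeta^j$, and define $V_j$ and $W_j$ in the same way. For small $c>0$ solve
$$i\dot\phi=\omega\phi+F_0(\phi,A),\qquad i\dot A=\int F_1(\phi,A)\,dx,\qquad\phi(0)=u_*,\quad A(0)=c,$$
where $A(\tau)$ is a scalar. When $c=0$ this system reduces to (6). So for small $c$ the solution exists on $[0,t]$ and is bounded uniformly in $c$.

Let $n\to\infty$ in a generic direction and take $\zeta=e^{-i\tau|n|^2}e_n$. Then $\phi+A\zeta$ solves (6) up to the source
$$-\Big(F_1-\int F_1\Big)\zeta-\sum_{j\ne0,1}F_j\zeta^j.$$
This is negligible, because $\big||jn+l|^2-j|n|^2\big|\to\infty$ unless $j=0$ or $(j,l)=(1,0)$. So the solution with data $u_*+ce_n$ equals $\phi+A\zeta+o(1)$.

Now $D_{2n}(u_*+ce_n)=D_{2n}(u_*)\to0$, and $\gamma_{2n}(t)=e^{-2it|n|^2}\gamma_0(t)$. Passing to the limit gives
$$\int W_2(\phi(t),A(t))=\gamma_0(t)e^{-2i\theta_c}\int W_2(u_*,c),\qquad\theta_c=\iint V_0(\phi,A). \tag{19}$$

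Put $\beta_q=\lambda(m+1)\binom mq^2|A|^{2q}|\phi|^{2m-2q}$. The binomial theorem gives
$$V_0=\sum_{q=0}^m\beta_q,\qquad F_1=A\sum_{q=0}^m\frac{\beta_q}{q+1}.$$
It also shows that $W_2$ is a positive multiple of $\lambda A^2$ when $A\neq0$. Consequently
$$A(t)=c\,e^{-i\theta_c+i\epsilon_c},\qquad\epsilon_c=\iint\sum_{q=1}^m\frac q{q+1}\beta_q.$$
The $\beta_q$ all have the sign of $\lambda$ and $\beta_m\neq0$, so $\epsilon_c\ne0$. Also $\epsilon_c\to0$ as $c\to0$. But (19) says that $\gamma_0(t)$ is a positive multiple of $e^{2i\epsilon_c}$ for every small $c$. This is a contradiction.

Now fix a value $(z_k)$ and a point of its level set. By what we have shown and analyticity, some real or imaginary part $\psi$ of some $D_k-z_k$ has a nonzero derivative at this point. Since trigonometric polynomials are dense in $\mathcal A$, we may take it to be a partial derivative in the real Fourier coordinates. Choosing one of lowest order places the point in a set
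$$\{\partial^\beta\psi=0,\ \partial_a\partial^\beta\psi\ne0\}.$$
Such a set meets each line in the $a$th coordinate direction in countably many points, so it is $\mu$-null by Fubini's theorem. There are only countably many such sets. ∎

**Proof of Theorem 4.** By (8) and Lemma 9, $B(u(t),u(t))-B(u^\sharp,u^\sharp)\to0$.

Let $\mathcal F_j$ be generated by the $g_n$ with $|n|\le N_j^{1-\eta}$. At scale $N_j$ the functions $v,a_n,b_n$ are $\mathcal F_j$-measurable. For large $j$, the Gaussians displayed in $u^\sharp$ are independent of $\mathcal F_j$ and are $\mathcal F_{j+1}$-measurable. Let $\mathcal E_{j,R}\in\mathcal F_j$ be the event that $v$ exists on $[0,t]$ with $[v]_0\le R$.

On this event $B(u^\sharp,u^\sharp)$ is, conditionally on $\mathcal F_j$, a quadratic form in $O(N^d)$ independent real Gaussians. By (8) it is bounded by $C_RN^{2-d}\sum|g_n|^2$. Its conditional variance is therefore at most $C_R'N^{4-d}\le C_R'$. Apply the strong law for martingales to
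$$1_{\mathcal E_{j,R}}\Big(B(u^\sharp,u^\sharp)-\mathsf E\big[B(u^\sharp,u^\sharp)\mid\mathcal F_j\big]\Big)$$
for each integer $R$. On $\mathcal E_t$ there is an $R$ such that $\mathcal E_{j,R}$ occurs for all large $j$. So it suffices to find the limit of the conditional mean, which equals
$$2\sum_{N/4\le|n|\le8N}c_n^2\,B(a_n(t),b_n(t)).$$

We have $|B(\phi,\psi)|\lesssim N^{2\nu+2}[\phi]_0[\psi]_0$. By Lemma 10, the quantity $2N^dc_n^2B(a_n(t),b_n(t))$ is therefore bounded. When $n=\lfloor N\xi\rfloor$ with $\xi$ generic, it equals
$$\sigma^2\frac{\chi(\xi)}{|\xi|^{2s+2}}\Big[e^{-2i\theta(t)}e^{-it(|n|^2+|k-n|^2)}\widehat{W(u_0)}(k)-\widehat{W(u(t))}(k)\Big]+o(1).$$
Almost every $\xi$ is generic. Write the sum over $n$ as an integral in $\xi$. The $o(1)$ term then disappears by dominated convergence, and the definitions of $\chi$ and $\gamma_k$ give (7).

It remains to check the hypotheses of Lemma 7. Hypothesis (a) follows from (7) and Lemma 11. For (b), on $\mathcal E_{j,R}$ the variable $\int u^\sharp\phi_N$ is conditionally a centered Gaussian with standard deviation at most $C_RN^{-s}\le C_RN^{-\nu-2}$. Together with Lemma 9, this gives $\int u(t)\phi_N\preceq N^{-\nu-2}$. ∎
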